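# Full boundary regularity for hypersurfaces minimizing an elliptic integrand

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a codimension one integral current minimizing an elliptic parametric integrand is regular at every point of a $C^{1,\alpha}$ boundary. This holds in every dimension and for every boundary multiplicity, with no density or convexity assumption. For area it is due to Hardt and Simon, White, and Steinbrüchel; the anisotropic case was open. As a special case we obtain $C^{1,\alpha}$ boundary regularity in Riemannian manifolds with $C^{1,1}$ metric, and both exponents are sharp.

## 1. Introduction

Let $n\ge2$ and let $U\subset\mathbb R^{n+1}$ be open. An *elliptic integrand* is a function $F(x,\nu)$ on $U\times\mathbb R^{n+1}$, positively 1-homogeneous in $\nu$ and positive for $\nu\ne0$, such that

- **(F1)** $F$, $D_xF$, $D_\nu F$ and $D^2_\nu F$ exist and are locally Lipschitz on $\{\nu\neq0\}$;
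- **(F2)** $D_\nu^2F(x,\nu)[\xi,\xi]>0$ whenever $\nu,\xi$ are nonzero and orthogonal.

We do not assume that $F$ is even in $\nu$. For an integer rectifiable $n$-current $T$ of locally finite mass, with unit normal $\nu_T$, put
$$\mathbf F(T;W)=\int_WF(x,\nu_T)\,d\|T\|.$$
Boundaries of sets are oriented by the outer normal. We call $T$ *$F$-minimizing* if $\mathbf F(T;W)\le \mathbf F(T+\partial S;W)$ for every open $W\Subset U$ and every integral $(n+1)$-current $S$ with compact support in $W$.

### Previously known results

For Euclidean area, Hardt and Simon [HS] proved regularity at every point of a $C^{1,\alpha}$ boundary. White [W] extended this to boundaries with multiplicity. Steinbrüchel [St] proved $C^{1,1/4}$ regularity at $C^2$ boundaries in smooth Riemannian manifolds. These results depend on the monotonicity formula, which is not available for general integrands.

For general $F$, Hardt [H] proved regularity at boundary points where the support has a supporting hyperplane. Lin [L] and Duzaar and Steffen [DS] proved it at points of density close to $1/2$. The best unconditional result is that of Novack and Resende [NR] (September 2026): every point of a multiplicity one boundary admits *some* flat blow-up. They prove this even for almost minimizers with differentiable boundary. Their blow-up may be two-sided, with multiplicities $k+1$ and $k$ on the two halves of a hyperplane. They state regularity at such points, and hence full boundary regularity, as an open problem [NR, Remark 1.4].

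### New results

We solve this problem. Let $0<\alpha<1$, and let $\Gamma\subset U$ be a relatively closed, oriented, embedded $(n-1)$-dimensional submanifold of class $C^{1,\alpha}$.

**Theorem 1.** *Let $F$ be an elliptic integrand and let $T$ be $F$-minimizing with $\partial T=[\![\Gamma]\!]$. Every $p\in\Gamma$ has a neighbourhood in which one of the following holds.*

*(a) $T=[\![M]\!]$, where $M$ is an embedded $C^{1,\alpha}$ hypersurface with boundary $\Gamma$.*

*(b) $T=[\![M]\!]+k[\![N]\!]$ for an integer $k\ge1$. Here $N\supset\Gamma$ is an embedded $C^{1,\alpha}$ hypersurface without boundary, and $M$ is one of the two halves into which $\Gamma$ divides $N$, with the same orientation.*

In particular, boundary tangent cones exist and are unique. Interior singularities, which occur already in $\mathbb R^4$ [Mo], cannot accumulate at $\Gamma$.

Call $M$, and in case (b) also the other half of $N$, the *pages* of $T$ at $p$.

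**Theorem 2.** *Suppose instead that $\partial T=Q[\![\Gamma]\!]$ for an integer $Q\ge1$. Near each $p\in\Gamma$ we have $T=T_1+\dots+T_Q$ and $\|T\|=\sum\|T_i\|$, where each $T_i$ is as in Theorem 1. Any two pages of these currents either coincide near $p$ or have different tangent half-hyperplanes at $p$.*

**Corollary 3.** *Theorems 1 and 2 hold for area minimizing hypersurfaces in a Riemannian manifold with $C^{1,1}$ metric. For each $\beta\in(0,1)$, Theorem 1 fails for some $C^{1,\beta}$ metric and some smooth $\Gamma$.*

This improves [St] in the regularity of the metric, of the boundary, and of the conclusion. The exponent $\alpha$ is optimal because $\Gamma$ is the boundary of $M$.

**Corollary 4.** *Let $F=F(\nu)$ be a smooth elliptic integrand on $\mathbb R^3$. Every $C^{1,\alpha}$ Jordan curve bounds a compact embedded oriented $C^{1,\alpha}$ surface that minimizes $\mathbf F$ among all integral currents with that boundary.*

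### Method

We lift $T$ to the boundary of a single minimizing set in the universal cover of the complement of $\Gamma$. There the polar angle $\theta$ about $\Gamma$ is a real-valued function. The use of this angle goes back to [HS].

Section 3 proves an $L^1$–$L^\infty$ estimate for $\theta$ by an iteration in the style of De Giorgi. In [NR] the angle is bounded, by a barrier, after passing to a blow-up. Our estimate tolerates Hölder coefficients, so it applies to $T$ itself.

Section 4 shows that the largest and smallest limiting angles differ by a multiple of $2\pi$. It follows the scheme of [NR], using Hopf barriers as in [H] and removing half-hyperplanes one at a time. We give full proofs because we need quantitative versions.

Section 5 replaces the monotonicity formula. After projection, the two sheets that realize the extreme angles are ordered in the direction that forces the oscillation of $\theta$ to decay, as in Krylov's boundary estimate [K]. The resulting power decay contradicts Hopf's lemma unless the two sheets coincide.

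## 2. Preliminaries

Write $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R^2$ and also $x=(x',x_{n+1})$. Put $L=\{z=0\}$ and $\mathbb R^n_+=\{x'\in\mathbb R^n:x_n>0\}$. Balls in $\mathbb R^{n+1}$ and $\mathbb R^n$ are denoted $B_\rho(p)$ and $B'_\rho(q)$, and $B^+_\rho=B'_\rho(0)\cap\mathbb R^n_+$. We freely use the basic theory of currents and of sets of finite perimeter [Fe, Ma].

A sum of currents is *without cancellation* if the mass measures add. The energies then add too. Since $F(x,\cdot)$ is subadditive, each summand of such a decomposition of a minimizer is a minimizer.

### 2.1. Flattening the boundary

After a rigid motion, $p=0$ and $\Gamma=\{z=\psi(y)\}$ near $0$, with $\psi(0)=0$ and $D\psi(0)=0$. Let $\Psi(y,z)=(y,z+\psi(y))$. The current $\Psi^{-1}_\#T$ minimizes the integrand $F(\Psi(x),D\Psi(x)^{-\top}\nu)$. From now on $T$ and $F$ denote these new objects, so that $\Gamma=L$. We choose coordinates so that $[\![L]\!]=\partial[\![\mathbb R^n_+]\!]$, where $\mathbb R^n_+$ has normal $e_{n+1}$.

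The new integrand is only $C^{0,\alpha}$ in $y$. Since $D\Psi$ depends only on $y$, it keeps the regularity (F1) in the variables $(z,\nu)$.

Fix $\lambda\ge1$. For $0\le\delta\le1$, let $\mathcal F(\delta)$ be the class of 1-homogeneous integrands satisfying, for $|\nu|=1$,
$$\lambda^{-1}\le F\le\lambda,\qquad D^2_\nu F\ge\lambda^{-1}\ \text{on }\nu^\perp,\qquad \|F(x,\cdot)\|_{C^{2,1}(S^n)}\le\lambda,$$
$$|F(x,\nu)-F(\bar x,\nu)|\le\delta|x-\bar x|^\alpha .$$
Rescaling a ball of radius $\rho$ to unit size replaces $\delta$ by $\delta\rho^\alpha$. After a dilation, our integrand lies in $\mathcal F(1)$ on $B_2$, for a suitable $\lambda$. Until Section 5, constants $c,C$ depend only on $n,\lambda,\alpha$ unless stated otherwise.

We write $F_0=F(0,\cdot)$. For unit vectors $\nu,e$,
$$F_0(\nu)-DF_0(e)\cdot\nu\ge|\nu-e|^2/(2\lambda).\tag{2.1}$$
Indeed, along a great circle starting at $e$, the left side $\phi$ satisfies $\phi''+\phi\ge1/\lambda$ and $\phi(0)=\phi'(0)=0$.

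### 2.2. Interior theory

We use two known facts about sets minimizing the $F$-perimeter. Such a set is always identified with its set of points of density one.

**(D) Density estimates** (see [DM, §2]). A minimizing set $E$ is open. If $x\in\overline E$ and $B_s(x)$ lies in the domain, then $|E\cap B_s(x)|\ge cs^{n+1}$. The same holds for the complement. Consequently $\mathcal H^n(\partial E\setminus\partial^*E)=0$, and $L^1_{\rm loc}$ convergence of minimizers implies local Hausdorff convergence of their closures and boundaries. These estimates use only $\lambda^{-1}\le F\le\lambda$.

**(R) Interior regularity near a half-space** [B, SS, DS]. For our integrand there is $\beta\in(0,\alpha]$ with the following property. Let $x_j\to0$ and $\rho_j\to0$, and let $G_j$ be minimizing in $B_{\rho_j}(x_j)$. Suppose $(G_j-x_j)/\rho_j\to\{x_{n+1}<0\}$ in $L^1(B_1)$. Then for large $j$ these rescaled sets agree in $B_{1/2}$ with subgraphs of functions tending to $0$ in $C^{1,\beta}$. The analogous statement holds for the opposite half-space.

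For the original integrand, (R) is the small excess regularity theorem. The excess tends to zero by (2.1) and the convergence of the energies of minimizers. The statement is preserved by the $C^{1,\alpha}$ change of variables $\Psi$.

### 2.3. The universal cover

Let $X=\{(y,r,\theta)\}=\mathbb R^{n-1}\times(0,\infty)\times\mathbb R$, and put
$$\Pi(y,r,\theta)=(y,r\cos\theta,r\sin\theta),\qquad\tau(y,r,\theta)=(y,r,\theta+2\pi).$$
We pull back the Euclidean metric and the integrand by $\Pi$, and identify tangent vectors with vectors of $\mathbb R^{n+1}$. The unit polar vectors are $e_r,e_\theta$. For $p\in L$ put $\tilde B_\rho(p)=\Pi^{-1}(B_\rho(p))$, and let $H_b=\{\theta=b\}$. We identify $\{|\theta|<\pi/2\}$ with $\{x_n>0\}$, so that $H_0=\mathbb R^n_+$.

Closures, boundaries and the perimeter $P$ of subsets of $X$ are taken in $X$. We write $\mathbf F(E;W)=\int_{\partial^*E\cap W}F(x,\nu_E)\,d\mathcal H^n$.

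A set $E$ is *minimizing in $\tilde B_R$* if it has finite perimeter there and $\mathbf F(E;\tilde B_R)\le\mathbf F(E';\tilde B_R)$ whenever $E\triangle E'$ has finite volume and lies in $\tilde B_s$ for some $s<R$. It is *entire* if this holds for all $R$.

Translations along $L$, dilations and rotations $\theta\mapsto\theta+b$ take minimizers to minimizers of the transformed integrands. So does the *mirror map*
$$E\mapsto\{(y,r,\theta):(y,r,-\theta)\notin\overline E\}.$$
Rotations and the mirror map preserve $\mathcal F(\delta)$. Thus each upper bound for $\theta$ on $E$ has a mirror version, a lower bound for $\theta$ on the complement.

**Lemma 2.1.** *Let $g\in L^1(\mathbb R^{n+1})$ have compact support, and suppose $Dg$ is a finite measure on $\mathbb R^{n+1}\setminus L$. Let $Y$ be a $C^1$ vector field off $L$, with $Y$ and $\operatorname{div}Y$ bounded on bounded sets. Then*
$$\int g\operatorname{div}Y=-\int_{\mathbb R^{n+1}\setminus L}Y\cdot Dg.$$
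*In particular $g\in BV(\mathbb R^{n+1})$ and $|Dg|(L)=0$.*

*Proof.* If $g$ is bounded, multiply $Y$ by a cutoff that vanishes for $r<\varepsilon$ and equals $1$ for $r>2\varepsilon$. The gradient of the cutoff contributes $O(\varepsilon)$. In general, truncate $g$. The truncations converge in $L^1$, and by the coarea formula their gradients converge in total variation off $L$. ∎

Let $G\subset\tilde B_s$ have finite volume and finite perimeter. Applying the lemma to the sum of $1_G$ over the fibres of $\Pi$ gives, for such fields $Y$,
$$\int_G\operatorname{div}Y=\int_{\partial^*G}Y\cdot\nu_G\,d\mathcal H^n.\tag{2.2}$$

Suppose also that $G\subset E$, where $E$ is minimizing in $\tilde B_R$ and $s<R$. Up to a null set, $\partial^*G$ is the union of $\partial_{\rm in}G=\partial^*G\cap E$ and $\partial_{\rm out}G=\partial^*G\cap\partial^*E$. Comparing $E$ with $E\setminus G$ gives
$$\int_{\partial_{\rm out}G}F(x,\nu_G)\le\int_{\partial_{\rm in}G}F(x,-\nu_G),\qquad\text{so}\qquad\mathcal H^n(\partial_{\rm out}G)\le\lambda^2\mathcal H^n(\partial_{\rm in}G).\tag{2.3}$$

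Now let $\partial T=Q[\![L]\!]$. In $B_1$ the cycle $T-Q[\![\mathbb R^n_+]\!]$ equals $\partial(g[\![\mathbb R^{n+1}]\!])$ for some $g\in BV(B_1;\mathbb Z)$. On $\tilde B_1$ define
$$u=g\circ\Pi-Q\lfloor\theta/2\pi\rfloor.\tag{2.4}$$
Then $-Du$ is the pullback of $\nu_T\|T\|$, and $u\circ\tau=u-Q$.

**Lemma 2.2.** *Let $Q=1$ and $E=\{u\ge1\}$. Then $E\subset\tau E$, the set $(E\triangle\{\theta<0\})\cap\tilde B_1$ has finite volume, and $E$ is minimizing in $\tilde B_1$. Locally off $L$ we have $T=\sum_{j\in\mathbb Z}\partial[\![\tau^jE]\!]$, without cancellation.*

We call $E$ the *lift* of $T$.

*Proof.* We have $\tau^jE=\{u\ge1-j\}$. This gives the inclusion, and the coarea formula gives the decomposition. Hence $\mathbf F(E;\tilde B_1)=\mathbf F(T;B_1)$. The volume in question equals $\int|g|$.

Let $E'$ be a competitor of finite perimeter, and let $g'$ be the sum of $1_{E'}-1_E$ over the fibres. By Lemma 2.1, $g'$ is an integer-valued $BV$ function with compact support in $B_1$. Put $T'=T+\partial(g'[\![\mathbb R^{n+1}]\!])$. Then $\nu_{T'}\|T'\|$ is the pushforward under $\Pi$ of $\nu_{E'}\mathcal H^n\llcorner\partial^*E'$. By minimality and subadditivity,
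$$\mathbf F(E;\tilde B_1)=\mathbf F(T;B_1)\le\mathbf F(T';B_1)\le\mathbf F(E';\tilde B_1).\qquad∎$$

## 3. The angle estimate

Put $\kappa=1/(2n+2)$.

**Proposition 3.1.** *There are $\eta_*>0$ and $C$ with the following property. Let $0<\eta\le\eta_*$, let $E$ be minimizing in $\tilde B_1$ for some $F\in\mathcal F(\eta)$, and suppose that for some $k\in\mathbb R$*
$$|E\cap\{\theta>k\}\cap\tilde B_1|\le\eta.$$
*Then $\theta\le k+C\eta^\kappa$ on $E\cap\tilde B_{1/4}$.*

*Proof.* **Step 1.** We find $K\ge1$ such that, whenever the hypotheses hold and $h:=K\eta^\kappa\le1$,
$$|E\cap\{\theta>k+h\}\cap\tilde B_{1/2}|\le2^{-n-2}\eta.\tag{3.1}$$

Since $|\nabla\theta|=1/r$, the coarea formula provides $t\in(k+h/2,k+h)$ and $s\in(1/2,3/4)$ for which the sets
$$A_1=E\cap H_t\cap\tilde B_s,\qquad A_2=E\cap\{\theta>t\}\cap\partial\tilde B_s$$
satisfy $\int_{A_1}r\le C\eta/h$ and $\mathcal H^n(A_2)\le C\eta$. Let
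$$G=E\cap\{\theta>t\}\cap\tilde B_s,\qquad\Sigma=\partial_{\rm out}G,\qquad\nu=\nu_G.$$
Up to a null set $\partial_{\rm in}G=A_1\cup A_2$, and $\nu=-e_\theta$ on $A_1$. Since $\mathcal H^n(A_1)\le C$, (2.3) gives $\mathcal H^n(\Sigma)\le C$. Freezing the coefficients in (2.3) then gives
$$\int_\Sigma F_0(\nu)\le\int_{A_1}F_0(e_\theta)+C\eta.$$

We apply (2.2) to three vector fields. The first is $Y=DF_0(e_\theta)$. It is bounded, and by homogeneity $\operatorname{div}Y=-r^{-1}D^2F_0(e_\theta)[e_r,e_\theta]=0$. Hence
$$\int_\Sigma Y\cdot\nu\ge\int_{A_1}F_0(e_\theta)-C\eta.$$
Subtracting and using (2.1), we get
$$\int_\Sigma|\nu-e_\theta|^2\le C\eta.\tag{3.2}$$

The second field is $re_\theta$. It is divergence free and tangent to $A_2$, so $\int_\Sigma r\,\nu\cdot e_\theta=\int_{A_1}r$. Since $1=\nu\cdot e_\theta+\frac12|\nu-e_\theta|^2$, we obtain
$$\int_\Sigma r\le C\eta/h.\tag{3.3}$$

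If $x\in\overline G$, the ball of radius $hr(x)/8$ about $x$ lies in $\{\theta>k\}\cap\tilde B_1$. By (D), $c(hr(x))^{n+1}\le\eta$. Thus
$$r\le\sigma:=C\eta^{2\kappa}/h\quad\text{on }\overline G,\qquad\text{and}\qquad\sigma\le\sigma/h=C/K^2.\tag{3.4}$$

The third field is $re_r$. It has divergence $2$ and is tangent to $A_1$. Using $|\nu\cdot e_r|\le|\nu-e_\theta|$ and (3.2)–(3.4), we find
$$2|G|\le\Big(\sigma\int_\Sigma r\Big)^{1/2}\Big(\int_\Sigma|\nu-e_\theta|^2\Big)^{1/2}+\sigma\,\mathcal H^n(A_2)\le\frac{C\eta}{K}.$$
The constant $C$ does not depend on $K$, so (3.1) holds for $K$ large.

**Step 2.** Let $x=(y,r,\theta)\in E\cap\tilde B_{1/4}$ and $p=(y,0)$. For $j\ge0$ set
$$\rho_j=2^{-j-1},\qquad\eta_j=2^{n+1-j\alpha}\eta,\qquad k_0=k,\qquad k_{j+1}=k_j+K\eta_j^\kappa.$$
The integrand rescaled from $B_{\rho_j}(p)$ lies in $\mathcal F(\eta_j)$, and $\eta_j/2\le\eta_{j+1}$. If $\eta_*$ is small, Step 1 and induction give
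$$|E\cap\{\theta>k_j\}\cap\tilde B_{\rho_j}(p)|\le\eta_j\rho_j^{n+1}\qquad\text{for all }j.$$
Moreover $k_\infty:=\lim k_j\le k+C\eta^\kappa$.

Choose $j$ with $\rho_j/4\le r<\rho_j/2$. Suppose $\theta\ge k_\infty+h'$ with $0<h'\le1$. The ball of radius $h'r/8$ about $x$ then lies in $\{\theta>k_j\}\cap\tilde B_{\rho_j}(p)$, so (D) gives $h'\le C\eta^{2\kappa}$. For small $\eta_*$ this bound is less than $1$. Hence $\theta\le k_\infty+C\eta^{2\kappa}$. ∎

**Corollary 3.2.** *For the lift $E$ of $T$ there are $R,\Theta>0$ such that $\{\theta<-\Theta\}\subset E\subset\{\theta<\Theta\}$ in $\tilde B_R$.*

*Proof.* Dilate so that $F\in\mathcal F(\eta_*)$. By Lemma 2.2, the volume hypothesis of Proposition 3.1 holds with $\eta=\eta_*$ when $k$ is large. Apply the proposition and its mirror version. ∎

## 4. The extreme angles

**Lemma 4.1 (Hopf lemma with error).** *Let $\overline{B'_\sigma(q)}\subset B^+_{3/4}$. There are $c,C>0$, depending also on $q$ and $\sigma$, with the following property. Let $E$ be minimizing in $\tilde B_1$ for $F\in\mathcal F(\delta)$, with $E\cap\tilde B_1\subset\{\theta<0\}$. Suppose that $0\le\varepsilon\le c$ and that $E$ does not meet $B'_\sigma(q)\times(-\varepsilon,0)$. Then*
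$$\theta\le-c\varepsilon+C\delta^{\kappa/2}\qquad\text{on }E\cap\tilde B_{1/8}.$$

*Proof.* We may assume that $\delta$ is small and $\varepsilon>\delta^{1/2}$, since otherwise the claim is trivial.

Fix a smooth domain $\Omega$ with $B^+_{3/4}\subset\Omega\subset B^+_{7/8}$, and a nonzero $\zeta\in C_c^\infty(B'_\sigma(q))$ with $\zeta\ge0$. Let $\mathcal L=\sum_{i,j\le n}\partial_{ij}F_0(e_{n+1})\partial_{ij}$. Solve $\mathcal L\varphi_1=-\zeta$ and $\mathcal L\varphi_2=1$ in $\Omega$ with zero boundary values. By Hopf's lemma, $\varphi_1\ge c\operatorname{dist}(\cdot,\partial\Omega)$. Adding a small positive multiple of $\varphi_2$ and normalizing, we obtain $\varphi$ vanishing on $\partial\Omega$ with
$$c\operatorname{dist}(\cdot,\partial\Omega)\le\varphi\le1,\qquad\|\varphi\|_{C^2}\le C,\qquad\mathcal L\varphi\ge c\ \text{ on }\Omega\setminus B'_\sigma(q).$$

In the chart $\{|\theta|<\pi/2\}$ put
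$$G=E\cap\{x'\in\Omega,\ -\varepsilon\varphi(x')<x_{n+1}<0\},\qquad Y=DF_0(\varepsilon\nabla\varphi(x'),1).$$
No point of $G$ lies over $B'_\sigma(q)$. Hence $\operatorname{div}Y\ge\varepsilon(\mathcal L\varphi-C\varepsilon)\ge c\varepsilon$ on $G$.

The set $\partial_{\rm in}G$ lies in the graph of $-\varepsilon\varphi$, so it has bounded area, and $Y\cdot\nu_G=-F_0(-\nu_G)$ on it. By (2.1), (2.2) and (2.3),
$$c\varepsilon|G|\le\int_{\partial_{\rm out}G}F_0(\nu_G)-\int_{\partial_{\rm in}G}F_0(-\nu_G)\le C\delta.$$
So $|G|\le C\delta^{1/2}$. Since $\varphi\ge cx_n$ on $B^+_{1/2}$, we have $E\cap\{\theta>-c\varepsilon\}\cap\tilde B_{1/2}\subset G$. Now apply Proposition 3.1 in $\tilde B_{1/2}$ with $\eta=C\delta^{1/2}$, or with $\eta\downarrow0$ if $\delta=0$. ∎

**Lemma 4.2.** *Let $E\subset\{\theta<b\}$ be an entire minimizer of $F_0\in\mathcal F(0)$ whose closure meets $H_b$. Then $E$ agrees with $\{\theta<b\}$ in a neighbourhood of $H_b$. Moreover $E^\flat=\{\theta<b\}\setminus\overline E$ is an entire minimizer of $\check F_0(\nu)=F_0(-\nu)$, and*
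$$P(E^\flat;\tilde B_R)=P(E;\tilde B_R)-\mathcal H^n(B^+_R).\tag{4.1}$$

*Proof.* Take $b=0$. Suppose some point of $H_0$ is not in $\overline E$. For every large $R$, Lemma 4.1 then applies to $E/R$ with $\delta=0$ and some $\varepsilon>0$. It shows that $\overline E$ misses $H_0\cap\tilde B_{R/8}$. Thus the closure of any entire minimizer contained in $\{\theta<0\}$, for any integrand in $\mathcal F(0)$, either misses $H_0$ or contains it.

In our case, therefore, $H_0\subset\partial E$. By (D), almost every point of $H_0$ lies in $\partial^*E$, necessarily with normal $e_\theta$. So up to a null set $\partial^*E^\flat=\partial^*E\setminus H_0$, with the opposite normal. This proves (4.1).

If $E'$ is a competitor for $E^\flat$, then $\{\theta<0\}\setminus E'$ is a competitor for $E$. With energies computed in $\tilde B_R$,
$$\mathbf F_0(\{\theta<0\})+\check{\mathbf F}_0(E^\flat)=\mathbf F_0(E)\le\mathbf F_0(\{\theta<0\}\setminus E')\le\mathbf F_0(\{\theta<0\})+\check{\mathbf F}_0(E').$$
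So $E^\flat$ is minimizing. By (D), $\mathcal H^n(\partial E^\flat\cap H_0)=0$. By the first paragraph, the closure of $E^\flat$ misses $H_0$. ∎

Call $E$ *confined* if for some $R,\Theta>0$ it is minimizing in $\tilde B_R$ and satisfies there $E\subset\{\theta<\Theta\}$ and $\partial E\subset\{|\theta|\le\Theta\}$. By Corollary 3.2, the lift of $T$ and its mirror image are confined.

For confined $E$, apply (2.3) to $G=E\cap\{\theta>-\Theta-1\}\cap\tilde B_\rho(p)$. For small $\rho$ and $p\in L$ near $0$, this gives
$$P(E;\tilde B_\rho(p))\le C(1+\Theta)\rho^n.$$
Let $p_j\in L$, $p_j\to0$ and $\rho_j\to0$. Then a subsequence of $E_j=(E-p_j)/\rho_j$ converges to a set $E_\infty$, in the sense that $|(E_j\triangle E_\infty)\cap\tilde B_s|\to0$ for all $s$.

The limit is a confined entire minimizer of $F_0$. This follows as usual from lower semicontinuity, by gluing a competitor to $E_j$ along a sphere $\partial\tilde B_s$ on which the traces converge. Limits with $p_j=0$ are called *blow-ups*. By a diagonal argument, a blow-up of a blow-up is a blow-up.

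**Lemma 4.3.** *Let $E$ be confined and meet every $\tilde B_\rho$. Put $b(\rho)=\sup_{E\cap\tilde B_\rho}\theta$ and $b_0=\lim_{\rho\to0}b(\rho)$. Every blow-up of $E$ is contained in $\{\theta<b_0\}$ and agrees with this set near $H_{b_0}$.*

*Proof.* The function $b$ is monotone, and it is bounded because $\partial E$ meets every small $\tilde B_\rho$. Assume $b_0=0$, and let $E_\infty=\lim E/\rho_j$. The inclusion is clear. By Lemma 4.2, it suffices to show that $q=e_n/2$ lies in $\overline{E_\infty}$.

If not, the sets $E/\rho_j$ miss a fixed ball about $q$ for large $j$. Rotate them by $-b(\rho_j)$, which tends to $0$, and apply Lemma 4.1 with fixed $\sigma,\varepsilon>0$. We get $b(\rho_j/8)\le b(\rho_j)-c\varepsilon+o(1)$, a contradiction. ∎

**Lemma 4.4.** *Every confined $E$ has a blow-up of the form $\{\theta\in I\}$, where $I$ is a finite, possibly empty, union of open intervals with disjoint closures.*

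*Proof.* We use induction, for all integrands at once, on the integer part of
$$\limsup_{\rho\to0}P(E;\tilde B_\rho)/\mathcal H^n(B_\rho^+).$$
If $E$ misses some $\tilde B_\rho$, take $I=\emptyset$. Otherwise let $E_\infty$ be a blow-up. By Lemmas 4.3 and 4.2, the set $E_\infty^\flat=\{\theta<b_0\}\setminus\overline{E_\infty}$ is confined. By lower semicontinuity and (4.1), the displayed quantity is smaller by at least $1$ for $E^\flat_\infty$ than for $E$. In particular, this case does not occur at the base of the induction.

So $E^\flat_\infty$ has a blow-up of the required form. Hence so does $E_\infty$, and hence so does $E$. ∎

**Proposition 4.5.** *Let $E$ be the lift of $T$, and put*
$$b_0=\lim_{\rho\to0}\ \sup_{E\cap\tilde B_\rho}\theta,\qquad a_0=\lim_{\rho\to0}\ \inf_{\tilde B_\rho\setminus E}\theta.$$
*Then $b_0-a_0=2\pi m$ for an integer $m\ge0$, and some blow-up of $E$ has boundary $\bigcup_{i=0}^{2m}H_{b_0-i\pi}$.*

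*Proof.* Take a blow-up $\{\theta\in I\}$ as in Lemma 4.4. By Corollary 3.2, $I$ has an odd number of endpoints $t_0>\dots>t_{2m}$. By Lemma 4.3 and its mirror version, $t_0=b_0$ and $t_{2m}=a_0$. Since $E\subset\tau E$, we have $I-2\pi\subset I$. We may assume $m\ge1$.

Consecutive endpoints differ by at least $\pi$. Indeed, suppose a component $(t,t')$ of $I$ is shorter than $\pi$. Let $\nu_1\ne\nu_2$ be the outer normals of this wedge. Let $G$ be the product of $\{|y|<1\}$ with the triangle with vertices $0$, $se^{it}$, $se^{it'}$, lifted to the wedge. Then (2.3) gives
$$s\big(F_0(\nu_1)+F_0(\nu_2)\big)\le sF_0(\nu_1+\nu_2)+Cs^2.$$
For small $s$ this contradicts (2.1), applied with $e$ in the direction of $\nu_1+\nu_2$. The gaps of $I$ are treated by the mirror map.

Let $J=(t_1,t_0)$ and $J'=(t_{2m},t_{2m-1})$. For integers $j\ge0$, the intervals $J-2\pi j$ lie in $I$ and the intervals $J'+2\pi j$ miss $I$. Since $J'$ lies below $J$, the two intervals are disjoint modulo $2\pi$. Both have length at least $\pi$, so they have length exactly $\pi$ and project to complementary half-circles. Their translates therefore determine $I$ on $(t_{2m},t_0)$, and $t_i=t_0-i\pi$. ∎

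## 5. Proof of Theorem 1

Let $E$ be the lift of $T$. Constants may now depend on $F$ and $T$. Rotate so that $b_0=0$, and put
$$E^-=E,\qquad E^+=\tau^mE\supset E^-.$$
By Proposition 4.5, for each $\varepsilon>0$ there is $\rho>0$ such that
$$E^-\subset\{\theta<\varepsilon\}\quad\text{and}\quad E^+\supset\{\theta<-\varepsilon\}\qquad\text{in }\tilde B_\rho.\tag{5.1}$$

### 5.1. The two extreme sheets

Put $\ell(x',t,\xi)=F((x',t),(-\xi,1))$. For $|\xi|\le1$, Section 2.1 shows that $\ell_t,\ell_\xi,\ell_{\xi\xi}$ are bounded, $C^{0,\alpha}$ in $x'$ and Lipschitz in $(t,\xi)$, and that $\ell_{\xi\xi}$ is uniformly positive definite. A *solution* is a $C^1$ function $f$ with $|\nabla f|\le1$ that weakly satisfies
$$\operatorname{div}\ell_\xi(x',f,\nabla f)=\ell_t(x',f,\nabla f).\tag{5.2}$$
This is the Euler–Lagrange equation for minimizing subgraphs.

The difference $h=f_2-f_1$ of two solutions satisfies
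$$\operatorname{div}(A\nabla h+V_1h)=V_2\cdot\nabla h+V_0h,\qquad A=\int_0^1\ell_{\xi\xi}(x',f_2,\nabla f_1+s\nabla h)\,ds,\tag{5.3}$$
with bounded $V_0,V_1,V_2$. By Harnack's inequality [GT, Theorem 8.20], two ordered solutions on a connected open set that agree at one point coincide.

For $x'\in\mathbb R^n_+$ near $0$, define, in the chart $\{|\theta|<\pi/2\}$,
$$f^-(x')=\sup\{t:|t|<x_n,\ (x',t)\in E^-\},\qquad f^+(x')=\inf\{t:|t|<x_n,\ (x',t)\notin E^+\}.$$
Here $\sup\emptyset=-x_n$ and $\inf\emptyset=x_n$. Define also the contact set
$$Z=\{x'\in\mathbb R^n_+:\ (x',t)\in\partial E^-\cap\partial E^+\text{ for some }|t|<x_n\}.$$

**Lemma 5.1.** *Let $p_j\in L$, $p_j\to0$ and $\rho_j\to0$. Suppose that either*

*(i) $p_j=0$ for all $j$, or*

*(ii) $p_j+\rho_je_n\in Z$ for all $j$.*

*Let $\Omega\Subset\mathbb R^n_+$ be open. For large $j$, the functions $f^\pm$ are solutions on $p_j+\rho_j\Omega$ with $f^-\le f^+$, and over this set $E^\pm$ agrees near the graph of $f^\pm$ with its subgraph. Moreover $\rho_j^{-1}f^\pm(p_j+\rho_j\,\cdot)\to0$ in $C^{1,\beta}(\Omega)$. In case (ii), $f^-=f^+$ on $p_j+\rho_j\Omega$ for large $j$.*

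*Proof.* We may assume that $\Omega$ is convex and contains $e_n$. It suffices to argue along subsequences, so let $E_j^\pm=(E^\pm-p_j)/\rho_j\to E^\pm_\infty$. By (5.1),
$$E^-_\infty\subset\{\theta<0\}\subset E_\infty^+.$$
Both limits agree with $\{\theta<0\}$ near $H_0$. In case (i), this is Lemma 4.3 and its mirror version. In case (ii), the rescaled common boundary points converge to $e_n$ by (5.1), and we use Lemma 4.2 and its mirror version.

Cover $\overline\Omega$ by small balls and apply (R). For some $s>0$ and all large $j$, the sets $E_j^\pm$ agree in $\Omega\times(-s,s)$ with subgraphs of functions tending to $0$ in $C^{1,\beta}$. By (5.1), these functions are the rescaled $f^\pm$. They are ordered because $E^-\subset E^+$. In case (ii) they agree at $e_n$, and hence on $\Omega$. ∎

### 5.2. Decay of the oscillation

Fix $q=e_n/2$. For $p\in L$ put
$$b(p,\rho)=\sup_{E^-\cap\tilde B_\rho(p)}\theta,\qquad a(p,\rho)=\inf_{\tilde B_\rho(p)\setminus E^+}\theta,$$
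$$w(p,\rho)=b(p,\rho)-a(p,\rho),\qquad d(p,\rho)=\rho^{-1}(f^+-f^-)(p+\rho q).$$

**Proposition 5.2.** *There are $\gamma,\rho_1,C>0$ such that, for $0<\rho\le\rho_1$,*
$$0\le w(p,\rho)\le C\rho^\gamma,\qquad0\le d(p,\rho)\le C\rho^\gamma.$$
*This holds for $p=0$, and, if $m=0$, for all $p\in L\cap B_{\rho_1}$.*

*Proof.* We have $a(0,\rho)\le0\le b(0,\rho)$, and both tend to $0$ with $\rho$. If $m=0$, then $E^-=E^+$ and (5.1) shows that $Z$ contains a half-ball about $0$. In that case $\partial E$ meets $\tilde B_\rho(p)$, so
$$a(0,2\rho_1)\le a(p,\rho)\le b(p,\rho)\le b(0,2\rho_1).$$
Thus in all cases considered $w\ge0$, and $a,b$ are as small as we wish if $\rho_1$ is small.

Fix $p,\rho$, and write $a,b,w,d$ for the values at $(p,\rho)$. Let $\hat f^\pm=\rho^{-1}f^\pm(p+\rho\,\cdot)$. By Lemma 5.1, if $\rho_1$ is small, these are ordered rescaled solutions on $B'_{1/4}(q)$ with arbitrarily small $C^1$ norm. In particular $d\ge0$.

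By the definition of $a$ and $b$, the functions
$$v^-=x_n\tan b-\hat f^-,\qquad v^+=\hat f^+-x_n\tan a$$
are nonnegative on $B'_{1/4}(q)$. They satisfy
$$v^-(q)+v^+(q)=\tfrac12(\tan b-\tan a)+d\ge\tfrac12w+d.\tag{5.4}$$

Rescaling (5.2) and freezing its coefficients gives
$$\operatorname{div}\ell_\xi(p,0,\nabla\hat f^\pm)=\operatorname{div}O(\rho^\alpha)+O(\rho).$$
Linear functions solve the frozen homogeneous equation. So $v^\pm$ solve uniformly elliptic linear equations in divergence form with right sides of the same type. The inhomogeneous Harnack inequality [GT, Theorems 8.17 and 8.18] gives
$$\varepsilon^\pm:=\tfrac12\inf_{B'_{1/8}(q)}v^\pm\ge c\,v^\pm(q)-C\rho^\alpha.$$

Consider the box $B'_{1/16}(q)\times(-\varepsilon^-,0)$, rotated about $L$ by the angle $b$. Since $b$ and $\varepsilon^-$ are small, each of its points $(x',t)$ satisfies $x'\in B'_{1/8}(q)$, $|t|<x_n$ and
$$t>x_n\tan b-2\varepsilon^-\ge\hat f^-(x').$$
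So the box misses the rescaled $E^-$. Applying Lemma 4.1 after a rotation by $-b$, we get
$$b(p,\rho/8)\le b-c\,v^-(q)+C\rho^{\alpha\kappa/2}.$$
The mirror argument for $E^+$ gives
$$a(p,\rho/8)\ge a+c\,v^+(q)-C\rho^{\alpha\kappa/2}.$$
Subtracting and using (5.4), we obtain, with a new $c\in(0,1)$,
$$w(p,\rho/8)+c\,d(p,\rho)\le(1-c)\,w(p,\rho)+C\rho^{\alpha\kappa/2}.$$
Since $d\ge0$, iteration gives $w\le C\rho^\gamma$ for some $\gamma\in(0,\alpha\kappa/2)$. Since $w\ge0$, the same inequality then bounds $d$. ∎

### 5.3. The extreme sheets coincide

**Lemma 5.3.** *Let $f_1,f_2$ be functions on a half-ball about $0$. Suppose that for each open $\Omega\Subset\mathbb R^n_+$ and all small $\rho$ they are solutions on $\rho\Omega$ with $f_1\le f_2$, and that $\rho^{-1}f_i(\rho\,\cdot)\to0$ in $C^1(\Omega)$ as $\rho\to0$. If $(f_2-f_1)(\rho q)=O(\rho^{1+\gamma})$ for some $\gamma>0$, then $f_1(\rho q)=f_2(\rho q)$ for arbitrarily small $\rho$.*

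*Proof.* Otherwise $h=f_2-f_1$ satisfies $h(\rho q)>0$ for all small $\rho$. The functions $h_\rho=h(\rho\,\cdot)/h(\rho q)$ solve rescaled versions of (5.3). Locally uniformly, their leading coefficients tend to $A_0=\ell_{\xi\xi}(0,0,0)$ and their other coefficients tend to $0$.

By the Harnack, Hölder and Caccioppoli estimates, every sequence $\rho\to0$ has a subsequence along which $h_\rho$ converges locally uniformly in $\mathbb R^n_+$. The limit $h_0$ is a positive solution of $\operatorname{div}(A_0\nabla h_0)=0$ with $h_0(q)=1$. Harnack's inequality and the Hopf barrier in $B'_{1/2}(q)$ give $h_0(tq)\ge c_0t$ for $0<t<1$, where $c_0>0$ depends only on $A_0$.

Fix $t\in(0,1)$ with $t^{\gamma/2}<c_0$. Then $h(t\rho q)\ge t^{1+\gamma/2}h(\rho q)$ for all small $\rho$. Iterating gives $h(t^j\rho q)\ge t^{j(1+\gamma/2)}h(\rho q)$, which contradicts the assumed decay. ∎

By Lemma 5.1(i), Proposition 5.2 and Lemma 5.3, the set $Z$ contains points arbitrarily close to $0$.

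Let $\rho_2$ be small. The set $Z\cap B^+_{\rho_2}$ is closed in $B^+_{\rho_2}$, because by (5.1) the points $(x',t)$ in its definition satisfy $|t|\le x_n/2$. It is also open, by Lemma 5.1(ii), since every $x'\in\mathbb R^n_+$ has the form $p+\rho e_n$ with $p\in L$. Hence $Z\supset B^+_{\rho_2}$.

By Lemma 5.1(ii) again, $f:=f^-=f^+$ is a solution on $B^+_{\rho_2}$, and $|f|\le x_n$. Let $M$ be its graph, oriented upwards. It is a Lipschitz graph with $\partial[\![M]\!]=[\![L]\!]$ near $0$.

The sets $E,\tau E,\dots,\tau^mE$ lie between $E^-$ and $E^+$, so near $M$ they all agree with the subgraph of $f$. By Lemma 2.2,
$$T\text{ has multiplicity at least }m+1\text{ on }M,\text{ with the upward orientation.}\tag{5.5}$$

### 5.4. The case $m\ge1$

Put $T'=T-[\![M]\!]$. By (5.5), the sum $T=T'+[\![M]\!]$ is without cancellation. So in a small ball, $T'$ is a minimizing cycle. Since $m\ge1$, it has the same support as $T$.

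Write $T'=\sum_i\partial[\![G_i]\!]$ without cancellation, where the $G_i$ are the superlevel sets of an integer-valued $BV$ function. These sets are nested and minimizing. By (D) and the finiteness of the mass, only finitely many $\partial G_i$ meet a smaller ball. After shrinking it again, those that do all contain $0$. We discard the others.

Let $\rho_j$ be the scales that give the blow-up in Proposition 4.5. The boundary of that blow-up projects into $\{x_{n+1}=0\}$. By Corollary 3.2 and Hausdorff convergence away from $L$,
$$\operatorname{spt}T\cap B_{\rho_j}\subset\{|x_{n+1}|\le o(\rho_j)\}.$$
By (D), along a subsequence each $G_i/\rho_j$ converges in $B_1$ to a half-space bounded by $\{x_{n+1}=0\}$. Since the sets are nested, it is the same half-space for all $i$.

By (R), the $\partial G_i$ are ordered $C^{1,\beta}$ graphs of small slope near $0$. They are oriented upwards by (5.5). They solve (5.2) and pass through $0$, so they coincide.

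Thus $T'=k[\![N]\!]$ near $0$, where $k\ge1$ and $N$ is the graph of a $C^{1,\beta}$ solution over a full ball. Since $M\subset\operatorname{spt}T'=N$, this solution extends $f$, and we denote it by $f$ too. This is alternative (b), apart from the exponent.

### 5.5. The case $m=0$

Now $E^-=E^+=E$. By (5.1) and the definition of $f^\pm$, we have $\partial E=M$ near $0$. So $T=[\![M]\!]$ there.

By Proposition 5.2, as $\rho\to0$ the nested intervals $[a(p,\rho),b(p,\rho)]$ shrink to a point $\vartheta(p)$, and
$$|f(x')-x_n\tan\vartheta(p)|\le Cx_n|x'-p|^\gamma$$
for $p\in L$ and $x'\in\mathbb R^n_+$ near $0$. In particular $\tan\vartheta$ is $\gamma$-Hölder.

On $B'_{1/2}(e_n)$, the function $\rho^{-1}f(p+\rho\,\cdot)-x_n\tan\vartheta(p)$ is $O(\rho^\gamma)$ in $C^0$. By Lemma 5.1(ii), it is uniformly bounded in $C^{1,\beta}$. By interpolation, it is $O(\rho^s)$ in $C^{1,s}$ for some $s\in(0,\gamma)$. So at $x'=p+\rho e_n$,
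$$|\nabla f(x')-\tan\vartheta(p)\,e_n|\le C\rho^s,\qquad[\nabla f]_{C^{0,s}(B'_{\rho/2}(x'))}\le C.$$
Together with the Hölder continuity of $\tan\vartheta$, these bounds show that $f$ is $C^{1,s}$ up to $L$. This is alternative (a), apart from the exponent.

### 5.6. The optimal exponent

In both cases $f$ is a $C^{1,s}$ solution for some $s>0$. Its domain is either a ball, or a half-ball with $f=0$ on the flat boundary.

Fix a point $x_0'$ near $0$ in the closure of the domain, and put $A=\ell_{\xi\xi}(x_0',f(x_0'),\nabla f(x_0'))$. Taylor expansion of (5.2) gives
$$\operatorname{div}(A\nabla f)=\operatorname{div}R+O(1),\qquad|R(x')|\le C|x'-x_0'|^{s'},\qquad s'=\min\{\alpha,2s\}.$$
On a ball of radius $\rho$ about $x_0'$, or a half-ball if $x_0'$ is on the flat boundary, let $v$ solve $\operatorname{div}(A\nabla v)=0$ with the boundary values of $f$. Testing with $f-v$ gives
$$\int|\nabla f-\nabla v|^2\le C\rho^{n+2s'}.$$
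Since $s'<1$, the standard Campanato iteration, in the interior and at a flat Dirichlet boundary [GM, Chapter 5], gives $f\in C^{1,s'}$ near $0$. After finitely many repetitions, $f\in C^{1,\alpha}$.

Applying the $C^{1,\alpha}$ diffeomorphism $\Psi$ completes the proof of Theorem 1. ∎

## 6. Proofs of the remaining statements

**Proof of Theorem 2.** We first recover White's decomposition [W]. Let $g,u$ be as in (2.4). For $1\le i\le Q$ put
$$g_i=\Big\lfloor\frac{g+i-1}Q\Big\rfloor,\qquad u_i=\Big\lfloor\frac{u+i-1}Q\Big\rfloor=g_i\circ\Pi-\Big\lfloor\frac\theta{2\pi}\Big\rfloor,$$
and let $T_i=[\![\mathbb R^n_+]\!]+\partial(g_i[\![\mathbb R^{n+1}]\!])$. The $u_i$ are nondecreasing functions of $u$, and their sum is $u$. By the coarea formula, $T=\sum T_i$ without cancellation. Each $T_i$ is therefore minimizing with boundary $[\![L]\!]$, and Theorem 1 applies to it.

Suppose two pages have the same tangent half-hyperplane at $0$, which we take to be $H_0$. They are then graphs of $C^{1,\alpha}$ functions $f_1,f_2$ over a half-ball, vanishing on $L$, with $\nabla f_1(0)=\nabla f_2(0)=0$.

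In the wedge $\{|\theta|<\pi/4\}$ near $0$, each of the two pages is the whole boundary of a superlevel set of some $u_i$, and hence of a superlevel set of $u$. These two sets are nested. So both are subgraphs or both are supergraphs, and we may assume $f_1\le f_2$. The two functions solve the same equation (5.2), with $F(x,-\nu)$ in place of $F$ in the case of supergraphs.

Since $(f_2-f_1)(\rho q)=O(\rho^{1+\alpha})$, Lemma 5.3 and Harnack's inequality give $f_1=f_2$ near $0$. ∎

**Proof of Corollary 3.** In a chart, the area for a metric $\mathsf g$ has integrand
$$F(x,\nu)=\big(\det\mathsf g(x)\ \mathsf g^{ij}(x)\nu_i\nu_j\big)^{1/2}.$$
It satisfies (F1) and (F2) when $\mathsf g\in C^{1,1}$.

For sharpness we use branching geodesics, in the spirit of Hartman and Wintner [HW]. Let $\mu=(1+\beta)/2$. On $\mathbb R^{n-1}\times\mathbb R^2$, with coordinates $(y,s,t)$, take the $C^{1,\beta}$ metric
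$$\mathsf g=dy^2+(1+|t|^{2\mu})(ds^2+dt^2).$$
The form $dy_1\wedge\dots\wedge dy_{n-1}\wedge(ds+|t|^\mu dt)$ has comass one and is the differential of a $C^1$ form. It calibrates the product of $\mathbb R^{n-1}$ with any solution curve of $dt/ds=|t|^\mu$. In particular it calibrates both
$$\{t=0\}\qquad\text{and}\qquad\{s>0,\ t=((1-\mu)s)^{1/(1-\mu)}\}.$$
The sum of these two currents is area minimizing. Its boundary is $\{s=t=0\}$ with multiplicity one. Its support is not a manifold, with or without boundary, at any boundary point. ∎

**Proof of Corollary 4.** The direct method gives a minimizer $T$ of finite mass, and the density estimates show that its support is compact. By the interior regularity theorem in $\mathbb R^3$ [SSA], $\operatorname{spt}T\setminus\Gamma$ is a smooth embedded surface on which $T$ has locally constant multiplicity.

Alternatives (a) and (b) of Theorem 1 are mutually exclusive open conditions on the connected curve $\Gamma$. So one of them holds along all of $\Gamma$. If it were (b), then $\operatorname{spt}T$ would be a closed surface oriented by $\nu_T$, and subtracting it from $T$ would lower the energy. So (a) holds everywhere.

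For the same reason, $\operatorname{spt}T$ has no closed component. It is therefore a connected compact embedded surface with boundary $\Gamma$, and $T$ has multiplicity one on it. ∎
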